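\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Hy}{\mathbb H}
\newcommand{\oo}{\mathfrak o}
\newcommand{\pp}{\mathfrak p}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gal}{\mathrm{Gal}}

\begin{document}

\title{Salem numbers and the lengths of a fixed arithmetic hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a set of density zero, the translation lengths of any given orientation preserving arithmetic lattice of hyperbolic $n$-space. They are the lengths allowed by local conditions on traces, even when the lattice is not a congruence group. For lattices of the simplest type this tells which Salem numbers occur. As an application, the number of distinct lengths up to $L$ is asymptotic to a positive multiple of $e^{(n-1)L/2}$. We also show that every Salem number occurs in $\mathrm{SO}^+(n,1;\Z)$ for all large $n$.
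\end{abstract}

\maketitle

\section{Introduction}

\subsection{Salem numbers and the lengths of one lattice}

A real algebraic integer $\lambda>1$ is a \emph{Salem number} if $\lambda^{-1}$ is one of its conjugates and all conjugates other than $\lambda^{\pm1}$ have absolute value $1$. Degree $2$ is permitted. Write $\ell(\gamma)$ for the translation length of a hyperbolic (possibly loxodromic) isometry $\gamma$ of $\Hy^n$.

Let $\Gamma$ be an arithmetic lattice of the simplest type over a totally real field $K$. Emery, Ratcliffe and Tschantz \cite[Theorem 1.1]{ERT} proved that if $n$ is even, or if $\gamma\in\Gamma$ is a product of squares, then $\lambda=e^{\ell(\gamma)}$ is a Salem number with $K\subseteq\Q(\lambda+\lambda^{-1})$ and $\deg_K\lambda\le n+1$. They also proved that every such $\lambda$ comes from \emph{some} lattice. Chu and Murillo \cite{CM} determined the commensurability classes in which such a lattice can be found, and hence the lengths of $\Gamma$ up to rational multiples. Douba and Huang \cite{DH} realized $\log\lambda$ as a systole. In these existence results the lattice is chosen after $\lambda$. We fix the lattice, of any type, and ask which lengths it has.

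Let $n\ge2$, and let $\Gamma\subseteq\mathrm{Isom}^+(\Hy^n)$ be an arithmetic lattice with field of definition $k$ and distinguished place $v_0$ (see \S2). Let $\widetilde\Gamma$ be its preimage in $\Spin(n,1)$. The \emph{trace vector} $\chi(x)$ of $x\in\Spin(n,1)$ lists its traces in the fundamental representations. For $n=2,3$ it is the usual trace in $\mathrm{SL}_2$.

Let $p(t)$ be the characteristic polynomial of $x$ on $\R^{n+1}$, with a factor $t-1$ removed if $n$ is even. Its degree is $2m$, where $m=\lfloor (n+1)/2\rfloor$. To give $\chi(x)$ is to give $p$, a square root of $p(-1)$, and for odd $n$ a square root of $(-1)^mp(1)$. We call a hyperbolic $x$, and its trace vector, \emph{admissible} for $\Gamma$ if the following hold.
\begin{itemize}
\item[(A1)] The entries of $\chi(x)$ are algebraic integers, and for every integer $N\ge1$ there is $\gamma\in\widetilde\Gamma$ with $\chi(x)\equiv\chi(\gamma)\bmod N$.
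\item[(A2)] Every automorphism of $\C$ whose restriction to $k$ does not induce $v_0$ takes the eigenvalues of $\mathrm{Ad}\,x$ to the unit circle.
\end{itemize}

\begin{theorem}\label{main}
Let $\Gamma\subseteq\mathrm{Isom}^+(\Hy^n)$ be an arithmetic lattice, with $n\ge2$. Every hyperbolic element of $\widetilde\Gamma$ is admissible. Conversely:
\begin{enumerate}
\item The number of admissible trace vectors of length at most $L$ is asymptotic to a positive multiple of $e^{(n-1)L/2}$, and all but $o(e^{(n-1)L/2})$ of them belong to $\chi(\widetilde\Gamma)$.
\item If $\Gamma$ is a congruence lattice, there is a number field $k'$ such that $\chi(\widetilde\Gamma)$ contains every admissible trace vector whose polynomial $p$ has as Galois group over $k'$ the Weyl group of $\Spin(n+1,\C)$.
\item The number of distinct translation lengths $\ell(\gamma)\le L$, with $\gamma\in\Gamma$, is asymptotic to $c_\Gamma e^{(n-1)L/2}$. The constant $c_\Gamma$ is positive and depends only on the congruence closure of $\Gamma$.
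\end{enumerate}
\end{theorem}

In particular, a noncongruence lattice has almost all the lengths of its congruence closure. For noncongruence lattices the proof uses the Margulis--Platonov conjecture for the ambient group. This is classical except for some lattices with $n=5$ or $7$ that are not of the simplest type. For those alone we rely on the recent preprint \cite{OAI}.

Following \cite{ERT}, a lattice of the simplest type is \emph{classical} if it consists of matrices over $K$. This is automatic for even $n$.

\begin{corollary}\label{salem}
Suppose that $\Gamma$ is also classical, of the simplest type over $K$. With $o(Q^{(n-1)/2})$ exceptions, a Salem number $\lambda\le Q$ equals $e^{\ell(\gamma)}$ for some $\gamma\in\Gamma$ if and only if $K\subseteq\Q(\lambda+\lambda^{-1})$, $\deg_K\lambda=2m$, and the minimal polynomial of $\lambda$ over $K$ satisfies {\rm(A1)} for some choice of the square roots. The number of such $\lambda$ is asymptotic to $c_\Gamma Q^{(n-1)/2}$.
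\end{corollary}

\subsection{Multiplicities}

Belolipetsky, Lal\'in, Murillo and Thompson \cite{BLMT} asked what proportion of the Salem numbers of a given degree come from a fixed orbifold. There are $\asymp Q^m$ Salem numbers of degree $2m$ up to $Q$ \cite{GG}. So for $K=\Q$, Corollary \ref{salem} gives a proportion $\asymp Q^{-1/2}$ for even $n$ and $\asymp Q^{-1}$ for odd $n$.

The \emph{mean multiplicity} up to $L$ is the number of oriented primitive closed geodesics of length at most $L$ divided by the number of their distinct lengths.

\begin{corollary}\label{mult}
The mean multiplicity of any orientable arithmetic hyperbolic $n$-orbifold $\Hy^n/\Gamma$ is asymptotic to $e^{(n-1)L/2}/((n-1)c_\Gamma L)$.
\end{corollary}

For $n=2$ see Luo and Sarnak \cite{LS}. For $n=3$, Marklof \cite{Mar} found the asymptotics for Bianchi groups. For other quaternion groups he stated a gap conjecture, which is assumed in the compact case of \cite{BLMT}. For $n\ge4$ the earlier results we know are lower bounds for noncompact orbifolds. They are of order $e^{(\lfloor n/2\rfloor-1)L}/L$, with a further loss of $L$ for $n=5,7$ \cite{BLMT,Gr}, and of order $e^{(n-1)L/2}/L^2$ for classical lattices with $n$ odd \cite{CMRT}.

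Kontorovich and Zhang \cite{KZ} conjectured a density one principle of the kind in Theorem \ref{main}(1) for subgroups of arithmetic groups, and proved cases of it for covers of the modular surface. We treat only lattices. We do not treat orientation reversing elements, and we obtain no rate in the error terms.

\subsection{One sequence of lattices for all Salem numbers}

Theorem \ref{main} is about Salem numbers of the largest possible degree. By raising the dimension we can reach every Salem number. Let $\Gamma_n=\mathrm{SO}^+(n,1;\Z)$.

\begin{theorem}\label{univ}
Let $\lambda$ be a Salem number of degree $d$. Then $\log\lambda$ is a translation length of $\Gamma_n$ for all sufficiently large $n$. Any $n\ge d+6$ will do, unless $d\equiv6\bmod8$ and $\Q(\lambda)/\Q(\lambda+\lambda^{-1})$ is unramified at all finite primes.
\end{theorem}

By the counts above, no lattice as in Theorem \ref{main} realizes all Salem numbers of degree $d$ if $n\le d$. Together with \cite[Theorem 5.2]{ERT}, Theorem \ref{univ} gives the following.

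\begin{corollary}
The translation lengths of the groups $\Gamma_n$, $n\ge2$, are exactly the logarithms of Salem numbers. Hence Lehmer's number $\lambda_0$ is the least Salem number if and only if no $\Hy^n/\Gamma_n$ has a closed geodesic shorter than $\log\lambda_0$.
\end{corollary}

The closest work is the study of isometries of even unimodular lattices with a prescribed characteristic polynomial \cite{GM,BT,BF,Ta}. We use its twisting and gluing methods. The additional step is to find a cyclotomic factor that removes the global obstruction for every $\lambda$.

\subsection{Outline}

In \S2 we set up notation, and in \S3 we prove three lemmas on algebraic groups. In \S4 we count admissible trace vectors. In \S5 we show that most of them are carried by many closed geodesics of the congruence closure. This uses Siegel's mass formula in the manner of Borovoi and Rudnick \cite{BR}. The exceptions in Theorem \ref{main}(2) allow for the selectivity found by Chinburg and Friedman \cite{CF}. In \S6 we show that most elements of the congruence closure are rationally conjugate into $\Gamma$. The starting point is Serre's argument on Hecke operators and noncongruence subgroups in \cite{Th}. We prove Theorem \ref{main} in \S7 and Theorem \ref{univ} in \S8.

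\section{Background and notation}

\subsection{Arithmetic lattices}

There is an absolutely almost simple, simply connected group $G$ over a number field $k$, with $G(k_{v_0})=\Spin(n,1)$ and $G(k_v)$ compact at the other infinite places, such that $\Gamma$ is commensurable with the image of $G(\oo_k)$. The place $v_0$ is real unless $n=3$, when it is complex and $G$ has type $A_1$. Embed $\bar k$ in $\C$ along $v_0$. Let $Z$ be the center of $G$, let $W$ be its Weyl group, and let $\pi:G\to H=G/Z$ be the quotient map. Then $\Gamma\subseteq H(k)$ by \cite[Proposition 1.2]{BP}. We use strong and weak approximation and the Hasse principle as in \cite{PlR}. The adeles of $k$ are $\A=k_\infty\times\A_f$. Put $\rho=(n-1)/2$. Implied constants may depend on $\Gamma$.

Fix a compact open subgroup $\mathcal K=\prod\mathcal K_v$ of $H(\A_f)$ containing $\Gamma$. A \emph{level} is a group $P=G(k)\cap\bar P$, where $\bar P=\prod\bar P_v\subseteq G(\A_f)$ is a compact open subgroup normalized by $\mathcal K$, with $\pi(\bar P)\subseteq\mathcal K$ and $P\cap Z=1$. By strong approximation $P$ is dense in $\bar P$. We identify $P$ with $\pi(P)$.

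The lattice $\Gamma$ is a \emph{congruence lattice} if it contains a level. Its \emph{congruence closure} is $\Lambda=\bigcap_P\Gamma P$. We have $\Lambda=\Gamma P$ for all sufficiently small levels, and from now on we use only these.

For a level $P$, choose a finite set $V_P$ of primes outside which $G$ has good reduction, $\bar P_v=G(\oo_v)$ and $\mathcal K_v=H(\oo_v)$. Put
\[U_P=\prod_{v\in V_P}\pi(\bar P_v)\times\prod_{v\notin V_P}H(\oo_v).\]

\subsection{Trace vectors}

Let $x\in\Spin(n,1)$ be hyperbolic. Write the roots of $p$ as $z_1^{\pm1},\dots,z_m^{\pm1}$, with $z_1=e^{\ell(x)}$, and put
\[\tau_j=z_j+z_j^{-1},\qquad R(t)=\prod(t-\tau_j).\]
The fundamental characters are of two kinds. The \emph{exterior} characters are affine functions of the coefficients of $R$. The \emph{spin} characters are $s$ for even $n$, and $(s\pm s')/2$ for odd $n$, where
\[s^2=\prod(\tau_j+2),\qquad s'^2=\prod(\tau_j-2).\]
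For $n=3$ the two spin characters are complex conjugates, and we keep one.

Trace vectors lie in a real vector space $\fB$ of dimension $m$. For $a\in\fB$, each coefficient of the corresponding polynomial $R_a$ is an affine function of the exterior characters plus a quadratic form in the spin characters. Two points of $\fB$ have the same $R_a$, or equivalently the same $p_a$, exactly when they differ by the signs of $s$ and $s'$. Let $\mathfrak S$ be this group of sign changes, of order $2$ or $4$.

Let $\fB(L)$ be the set of trace vectors of hyperbolic elements of length at most $L$. It is stable under $\mathfrak S$, as one sees by negating $x$ and conjugating by a reflection. So it consists of all $a\in\fB$ for which $R_a$ has one root in $(2,2\cosh L]$ and the others in $[-2,2]$.

\subsection{Rational structures}

Let $x_1,\dots,x_h\in\widetilde\Gamma$ represent the cosets of $\widetilde\Gamma\cap G(k)$. The Galois conjugates of $x_i$ lie in $x_iZ$. Hence $X_i=x_iG$ is a twisted form of the variety $G$, with $X_i(k)=x_iG(k)$, and $H$ acts on it by conjugation over $k$. We have $X_i(k_{v_0})=\Spin(n,1)$. At the other infinite places $X_i(k_v)$ is the compact form.

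The map $\chi$ is a $k$-morphism from $X_i$ to a $k$-vector space $\fA_i$, with $\fA_i(k_{v_0})=\fB$. The Galois group permutes the fundamental characters up to roots of unity. So, by Hilbert's Theorem 90, $\fA_i(k)$ is a direct sum of lines over finite extensions of $k$, one for each Galois orbit on the Dynkin diagram.

Let $Y_a=\chi^{-1}(a)$. The Weyl discriminant $\prod_\alpha(1-\alpha(x))$ is a polynomial $D(a)$ on $\fA_i$. We use the following results of Steinberg \cite{S1}, which remain true modulo almost all primes. Each $Y_a$ is geometrically irreducible, and $\chi$ is smooth on a dense open subset of it. If $D(a)\neq0$, then $\chi$ is smooth along $Y_a$, and $Y_a$ is one geometric conjugacy class. Its stabilizers are then maximal tori of $H$, forming a $k$-torus $T_a$ that depends only on $a$.

Fix a level $P_0$, and write $V=V_{P_0}$ and $U=U_{P_0}$, taking $V$ large enough for what follows. For $\pp\notin V$ of norm $q$, let $(1+s_\pp(a))q^{\dim Y_a}$ be the number of points of $Y_a(\mathbb F_q)$ at which $\chi$ is smooth. By the Lang--Weil estimate,
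\begin{equation}\label{LW}
s_\pp(a)=O(q^{-1/2}),\qquad |s_\pp(a)|\le\tfrac12 .
\end{equation}
Hensel's lemma then gives $\chi(X_i(\oo_\pp))=\fA_i(\oo_\pp)$.

The set $\Lambda_i=\widetilde\Lambda\cap X_i(k)$ is a finite union of cosets of $P_0$. Its closure in $X_i(\A_f)$ is a compact open set
\[\Xi_i=\Xi_{i,V}\times\prod_{\pp\notin V}X_i(\oo_\pp),\]
stable under conjugation by $U$, and $\Xi_i\cap X_i(k)=\Lambda_i$. This set is also the closure of $\widetilde\Gamma\cap X_i(k)$.

Let $\cR_i(L)$ be the set of $a\in\fA_i(k)$ that lie in $\fB(L)$, in $\chi(\Xi_i)$, and in $\chi(X_i(k_v))$ for each infinite $v\ne v_0$. \emph{The admissible vectors of length at most $L$ form the set $\bigcup_i\cR_i(L)$.} Indeed, in (A1) one index $i$ serves for all $N$, by the pigeonhole principle. A primitive sublattice is closed in the profinite topology, so (A1) says that $a\in\fA_i(k)\cap\chi(\Xi_i)$. Then (A2) is the condition at the infinite places $v\neq v_0$.

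\section{Linear algebraic group lemmas}

\begin{lemma}\label{class}
Let $U'\subseteq H(\A_f)$ be a compact open subgroup. Then $H_{U'}=H(k)H(k_\infty)U'$ is a normal subgroup of finite index in $H(\A)$. There is a finite Galois extension $k_{U'}/k$, splitting $G$, such that:
\begin{enumerate}
\item $H(k_\pp)\subseteq H_{U'}$ whenever $\pp$ splits completely in $k_{U'}$;
\item $T(\A)H_{U'}=H(\A)$ for every maximal $k$-torus $T$ of $H$ on whose characters $\Gal(\bar k/k_{U'})$ acts through all of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
By strong approximation, $H_{U'}$ is stable under multiplication by $\pi(G(\A))$, which contains all commutators. So it is a normal subgroup with abelian quotient, and the quotient is finite since class numbers are finite.

Let $\delta$ be the connecting map from points of $H$ to $\mathrm H^1(\cdot,Z)$. By the Hasse principle for $G$ and Poitou--Tate duality, each character of the quotient has the form
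\[\omega(h)=\sum_v\mathrm{inv}_v(\delta h_v\cup\eta),\qquad \eta\in\mathrm H^1(k,Z^\vee).\]
Choose $k_{U'}$ splitting $G$, so that these finitely many classes $\eta$ are inflated from $\Gal(k_{U'}/k)$. Then (1) holds.

Let $\omega\ne0$. By weak approximation for $H$, we have $\eta_\pp\ne0$ for infinitely many $\pp$. Take one that is unramified in $k_{U'}$. By the hypothesis of (2), its Frobenius element lifts to an element of $\Gal(\bar k/k)$ preserving a Weyl chamber of $T$. Chebotarev's theorem now gives a prime $\mathfrak q$ with $\eta_{\mathfrak q}\ne0$ whose decomposition group permutes the fundamental weights of $\pi^{-1}(T)$. Then $\mathrm H^1(k_{\mathfrak q},\pi^{-1}(T))=0$, so $\delta$ maps $T(k_{\mathfrak q})$ onto $\mathrm H^1(k_{\mathfrak q},Z)$. By local duality, $\omega$ is nonzero on $T(k_{\mathfrak q})$. This proves (2).
\end{proof}

Fix a Galois extension $k'$ of $\Q$ that contains $k_U$ and over which all the $x_i$ are defined. Call $a\in\fA_i(k)$ \emph{generic} if $p_a$ is separable and its Galois group over $k'$ is the Weyl group of $\Spin(n+1,\C)$. Then $p_a$ is irreducible over $k'$, $D(a)\ne0$, and $\Gal(\bar k/k')$ acts on the characters of $T_a$ through all of $W$. In particular $T_a$ is anisotropic.

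\begin{lemma}\label{hasse}
If $a\in\fA_i(k)$ is generic, then every $H(\A)$-orbit in $Y_a(\A)$ contains a point of $Y_a(k)$.
\end{lemma}

\begin{proof}
Embed $Z$ in an induced torus $Z'$ split by $k_U$, and put $H'=(G\times Z')/Z$. The map $H'\to H$ is onto on rational, local and adelic points. Lifting $\pi(x_i)$ to $H'(k)$ identifies $X_i$ with a fibre of $H'\to H'/G$, and $Y_a$ with a conjugacy class of $H'$. This class has a rational point in the quasi-split inner form \cite[Theorem 4.1]{K1}. Let $T'$ be the centralizer of that point.

By Kottwitz \cite[Theorem 6.6]{K2}, an adelic orbit contains a rational point if and only if a certain character of a finite group $\mathfrak K$ is trivial. The group $\mathfrak K$ consists of the Galois invariant elements of $\widehat T'/Z(\widehat H')$ whose coboundary in $\mathrm H^1(k,Z(\widehat H'))$ is locally trivial. Here hats denote complex dual groups.

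Let $\kappa\in\widehat T'$ represent such an element. Over $k'$ its coboundary is the homomorphism $\sigma\mapsto\sigma(\kappa)/\kappa$, which is trivial by Chebotarev's theorem. So $\kappa$ is fixed by $W$, and $\alpha^\vee(\alpha(\kappa))=1$ for every root $\alpha$ of $\widehat H'$. Since $H'$ has connected center, the coroots $\alpha^\vee$ are injective. Hence $\kappa$ is central, and $\mathfrak K$ is trivial.
\end{proof}

Groups of types $A_1$, $B$ and $D$ have a nonzero minuscule coweight $\mu$. Suppose that $G$ is split with good reduction at $\pp$, and that $\pp$ is unramified over a rational prime greater than $3$. Let $\varpi$ be a uniformizer, and put
\[K_0=G(\oo_\pp),\qquad K_1=\mu(\varpi)K_0\mu(\varpi)^{-1}.\]
These groups generate $G(k_\pp)$, since $K_0$ is a maximal subgroup.

\begin{lemma}\label{central}
Suppose that a topological central extension of $G(k_\pp)$ by a finite group has homomorphic sections $s_0$ over $K_0$ and $s_1$ over $K_1$ that agree on $K_0\cap K_1$. Then $s_0$ extends to a continuous homomorphic section over $G(k_\pp)$.
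\end{lemma}

\begin{proof}
We use the notation of \cite{S2}. Let $\alpha$ be the highest root, so that $\langle\alpha,\mu\rangle=1$. Choose a unit $b$ such that $b^2-1$ is a unit. The canonical lift of $x_{\pm\alpha}(t)$ is the commutator of any lifts of $h_{\pm\alpha}(b)$ and $x_{\pm\alpha}(t/(b^2-1))$. So $s_0$ and $s_1$ agree with the canonical lifts on their parts of these two root groups. For a unit $u$ we get
\[s_0(h_\alpha(u))=\tilde h_\alpha(u),\qquad
s_1(h_\alpha(u))=\tilde w_\alpha(u\varpi)\tilde w_\alpha(\varpi)^{-1}=\tilde h_\alpha(u\varpi)\tilde h_\alpha(\varpi)^{-1}.\]
Hence the Steinberg symbol satisfies $c(u,\varpi)=1$ for all units $u$.

By Moore \cite{Mo} and Matsumoto \cite{Mat}, $c$ determines the extension, and it is the norm residue symbol followed by a homomorphism on the roots of unity of $k_\pp$. Here the norm residue symbol is tame, so its values $(u,\varpi)$ generate the roots of unity. Thus $c=1$ and the extension splits. The splitting extends $s_0$ because $K_0$ is perfect.
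\end{proof}

\section{Counting admissible trace vectors}

In this section and the next we fix $i$ and drop it from the notation. Let $d_L$ act on $\fB$ by multiplying exterior characters by $e^L$ and spin characters by $e^{L/2}$. Its determinant is $e^{\rho L}$. Let it act on $\fA(\A)$ through the place $v_0$. Give $\fA(\A)$ the Haar measure for which $\fA(k)$ has covolume $1$. A set is \emph{Jordan} if it is relatively compact and its boundary has measure zero.

\begin{lemma}\label{lattice}
For a Jordan set $J\subseteq\fA(\A)$ we have
\[\#(\fA(k)\cap d_LJ)=(\mathrm{vol}\,J+o(1))e^{\rho L}.\]
Suppose that $J$ is the product of a box at infinity and a compact open subgroup equal to $\fA(\oo_\pp)$ for $\pp\notin V$. Then for every ideal $\mathfrak n$ prime to $V$, the proportion of these points in each residue class modulo $\mathfrak n$ differs from the uniform one by $O(e^{-\kappa L})$, where $\kappa>0$ is fixed.
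\end{lemma}

\begin{proof}
Consider one summand of $\fA(k)$. It is a number field of some degree $d$, in which we have a box of volume $Y\gg e^{L/2}$. Multiplication by a unit makes the sides of the box comparable. The usual lattice point estimate then counts each residue class with error $O(Y^{1-1/d})$, uniformly in $\mathfrak n$. Multiplying over the summands gives the second claim, and also the first for boxes times cosets of compact open subgroups. Jordan sets are approximated from inside and outside by finite unions of these.
\end{proof}

\begin{lemma}\label{region}
There is a Jordan set $J$ of positive volume such that $\cR(L)$ and $\fA(k)\cap d_LJ$ differ by $o(e^{\rho L})$ points. All but $o(e^{\rho L})$ points of $\cR(L)$ are generic. For each $\varepsilon>0$ there is $\delta>0$ such that, for large $L$, all but $\varepsilon e^{\rho L}$ points of $\cR(L)$ satisfy
\begin{equation}\label{disc}
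|D(a)|_{v_0}\ge\delta e^{2\rho L},\qquad |D(a)|_v\ge\delta\quad\text{for $v\in V$ and for infinite $v\ne v_0$}.
\end{equation}
\end{lemma}

\begin{proof}
The compact set $\chi(\Xi_V)$ has positive measure and its boundary lies in the zero set of $D$, because $\chi$ is a submersion where $D\neq 0$. The same holds for $\chi(X(k_v))$ at the infinite places $v\ne v_0$.

At $v_0$ the sets $d_L^{-1}\fB(L)$ are uniformly bounded. For $y\in\fB$, the polynomials $e^{-L}R_{d_Ly}(t)$ converge, locally uniformly in $y$, to a polynomial $R^\infty_y(t)=-\beta(y)t^{m-1}+\cdots$. Let $\fB_\infty$ be the open set where $0<\beta<1$ and $R^\infty_y$ has $m-1$ distinct roots in $(-2,2)$. It is nonempty, as one sees by taking $\ell(x)=L-1$ with fixed distinct rotation angles.

Suppose that $\beta(y)\ne0,1$ and that $R_y^\infty$ has simple roots different from $\pm2$. This excludes only a hypersurface. Then one root of $R_{d_Ly}$ is asymptotic to $\beta(y)e^L$, and the others converge to the roots of $R_y^\infty$. So for large $L$, locally uniformly in such $y$, we have $d_Ly\in\fB(L)$ if and only if $y\in\fB_\infty$. The first claim follows from Lemma \ref{lattice}, with
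\[J=\fB_\infty\times\prod_{v\mid\infty,\,v\ne v_0}\chi(X(k_v))\times\chi(\Xi).\]

The normalized absolute value $|D|_{v_0}^{1/2}$ equals $\prod_{j<l}|\tau_j-\tau_l|$, multiplied by $\prod_j|\tau_j-2|^{1/2}$ if $n$ is even. This is $\asymp e^{\rho L}$ when $d_L^{-1}a$ stays in a compact subset of $\fB_\infty$. So \eqref{disc} follows from Lemma \ref{lattice} as well.

Finally, regard $\fA(k)$ as the set of rational points of an affine space over $\Q$. Over the geometric function field of this space, $p_a$ has the full Weyl group as Galois group. So the nongeneric points form a thin set \cite[Chapter 3]{Se}. A thin set misses a fixed positive proportion of the residue classes modulo each of infinitely many primes \cite[\S3.6]{Se}. By Lemma \ref{lattice} it contributes $o(e^{\rho L})$ points.
\end{proof}

\section{Closed geodesics with a given trace vector}

Write $A_x$ for the axis of a hyperbolic element $x$. We measure the closed geodesics of $\Hy^n/\Lambda$ with trace vector $a$ by
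\[M(a)=\int_{\Lambda\backslash\Hy^n}\#\{x\in\Lambda_i:\chi(x)=a,\ d(z,A_x)\le1\}\,dz .\]
Dividing an invariant volume form on $X$ by a constant volume form on $\fA$ gives an $H$-invariant volume form $\omega_a$ on the smooth locus of each $Y_a$.

Fix $o\in\Hy^n$. Let $\psi$ be the indicator function of the set of $x\in X(\A)$ whose finite part lies in $\Xi$ and whose $v_0$-component is hyperbolic with axis within distance $1$ of $o$. Let $\sigma_\infty(a)$, $\sigma_V(a)$ and $\sigma_\pp(a)$, for $\pp\notin V$, be the integrals of the local factors of $\psi$ over $Y_a$ against $|\omega_a|$. Let $\cL(s,T_a)$ be the Artin $L$-function of the character group of $T_a$.

\begin{lemma}\label{mass}
For generic $a\in\cR(L)$ we have $M(a)\gg\sigma_\infty(a)\sigma_V(a)\mathcal E(a)$, where
\[\mathcal E(a)=\cL(1,T_a)\prod_{\pp\notin V}\cL_\pp(1,T_a)^{-1}\sigma_\pp(a).\]
\end{lemma}

\begin{proof}
Using Tamagawa measures, consider
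\[I=\int_{H(k)\backslash H_U}\ \sum_{x\in Y_a(k)}\psi(h^{-1}xh)\,dh .\]
The integrand is invariant under $U$. We have $H(k)\backslash H_U/U=\Lambda'\backslash H(k_\infty)$, where $\Lambda'=H(k)\cap U$ is commensurable with $\Lambda$. So $I$ is a constant multiple of $M(a)$.

Now unfold the sum over the $H(k)$-orbits in $Y_a(k)$. The stabilizer $T_x$ of $x$ is isomorphic to $T_a$, and $T_x(\A)H_U=H(\A)$ by Lemma \ref{class}(2). Therefore
\[I=\frac{\tau(T_a)}{[H(\A):H_U]}\sum_{x\in Y_a(k)/H(k)}\int_{T_x(\A)\backslash H(\A)}\psi(h^{-1}xh)\,dh .\]
The Tamagawa number $\tau(T_a)$ is bounded below, by Ono's formula and the bound on the rank. By Lemma \ref{hasse}, the adelic orbits of these $x$ cover $Y_a(\A)$. On each orbit, the quotient of the Tamagawa measures is a fixed multiple of
\[\cL(1,T_a)\,|\omega_a|_\infty\prod_\pp\cL_\pp(1,T_a)^{-1}|\omega_a|_\pp.\]
The Euler factors at $V$ are bounded above and below, and the lemma follows.
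\end{proof}

\begin{lemma}\label{Lfun}
We have $\cL(1,T_a)\asymp\cL(1+1/L,T_a)$ for all but $O(L)$ generic $a\in\cR(L)$.
\end{lemma}

\begin{proof}
Let $F$ be the Galois closure over $\Q$ of the splitting field of $T_a$. It has bounded degree, and $\log|\mathrm{disc}\,F|\ll L$. By Stark \cite[Lemma 3 and Theorem 3]{St}, for a small constant $c>0$ the function $\zeta_F$ has at most one zero $\beta$ with $|\beta-1|<c/L$. If $\beta$ exists, it is real and simple, and there is a quadratic field $F_0\subseteq F$ such that, for $F'\subseteq F$, we have $\zeta_{F'}(\beta)=0$ exactly when $F_0\subseteq F'$. Recall also that $\zeta_F/\zeta_{F'}$ is entire.

Let $\xi(s)$ be $(s-1)\zeta_{F'}(s)$, divided by $s-\beta$ if $\zeta_{F'}(\beta)=0$. For $1\le s\le1+1/L$, the Hadamard product gives
\[\frac{\xi'}{\xi}(s)=\sum_{\varrho\ne\beta}\mathrm{Re}\,\frac1{s-\varrho}+O(L),\]
where $\varrho$ runs over the nontrivial zeros. Since $|\varrho-1|\ge c/L$, each term is nonnegative and at most a constant times its value at $s=1+1/L$. At that point the sum is $O(L)$. Hence $\xi(1)\asymp\xi(1+1/L)$.

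By Artin's induction theorem, a bounded power of $\cL(s,T_a)$ is a product of bounded powers of the functions $\zeta_{F'}$. The factors $s-1$ cancel, because $T_a$ is anisotropic. The factors $s-\beta$ cancel unless the character of $F_0$, restricted to $\Gal(\bar k/k)$, occurs in the representation on the characters of $T_a$. That representation is irreducible. So the remaining case is that $n\le3$ and $T_a$ splits over $kF_0$.

By the Landau--Page theorem there is at most one $F_0$ for each $L$, if $c$ is small. The eigenvalue $\alpha(x)$ is then a unit of $kF_0$ of relative norm $1$ and logarithmic height $O(L)$. These units form a group of rank one in a field of bounded degree, so there are $O(L)$ of them. Each determines $a$ up to sign.
\end{proof}

\begin{theorem}\label{many}
Every generic $a\in\cR(L)$ has $M(a)>0$. For each $\varepsilon>0$ there is $\delta>0$ such that, for large $L$, all but $\varepsilon e^{\rho L}$ points $a\in\cR(L)$ satisfy $M(a)\ge\delta e^{\rho L}$.
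\end{theorem}

\begin{proof}
Let $a$ be generic. At an infinite place, $|\omega_a|_v$ is a constant times $|D(a)|_v^{1/2}$ times the quotient of fixed Haar measures on $H(k_v)$ and on the torus. This is Weyl's integration formula, since the Jacobian of $\chi$ on the torus is the Weyl denominator (see \cite[\S3]{FLN}). At $v_0$, the integral of $\psi$ against this quotient does not depend on $a$, because $\psi$ involves only the axis. Thus
\[\sigma_\infty(a)\gg\prod_{v\mid\infty}|D(a)|_v^{1/2}.\]
The function $\sigma_V$ is positive and locally constant on the part of $\chi(\Xi_V)$ where $D$ vanishes at no place of $V$. So \eqref{disc} implies $\sigma_\infty\sigma_V\gg_\delta e^{\rho L}$.

Let $\pp\notin V$ have norm $q$. By Hensel's lemma, $\sigma_\pp(a)\ge1+s_\pp(a)$. If $\pp\nmid D(a)$, then Lang's theorem gives
\begin{equation}\label{good}
\sigma_\pp(a)=1+s_\pp(a)=\frac{|G(\mathbb F_q)|}{|T_a(\mathbb F_q)|\,q^{\dim Y_a}}=(1+O(q^{-2}))\,\cL_\pp(1,T_a).
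\end{equation}
So $\mathcal E(a)>0$, and Lemma \ref{mass} gives $M(a)>0$. It remains to bound $\mathcal E(a)$ below for most $a$.

Put $z=e^{\theta L}$, where $\theta>0$ is a small constant. For $a$ as in Lemma \ref{Lfun}, Mertens' theorem gives
\[\cL(1,T_a)\asymp\cL(1+1/L,T_a)\asymp\prod_{N\pp\le z}\cL_\pp(1,T_a).\]
Only $O(1)$ primes of norm greater than $z$ divide $D(a)$. Hence \eqref{LW} and \eqref{good} give
\[\mathcal E(a)\gg\prod_{N\pp\le z}(1+s_\pp(a))\ge\exp\Big(\sum_{N\pp\le z}s_\pp(a)-\sum_{N\pp\le z}s_\pp(a)^2\Big),\]
where primes in $V$ are omitted.

We next average over the residues $a$ modulo $\pp$. A proportion $O(1/q)$ of them have $D(a)=0$, and the others have $s_\pp=O(1/q)$. So the mean of $s_\pp^2$ is $O(q^{-2})$, by \eqref{LW}. The mean of $s_\pp$ is also $O(q^{-2})$. This is because $X$ has $q^{\dim G}(1+O(q^{-2}))$ points over $\mathbb F_q$, and $\chi$ is smooth outside codimension $2$.

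Enclose $d_L^{-1}\cR(L)$ in a fixed product set $J'$ as in Lemma \ref{lattice}. That lemma, applied modulo primes and products of two primes, shows that the mean of $(\sum s_\pp)^2+\sum s_\pp^2$ over $\fA(k)\cap d_LJ'$ is
\[O(1)+O(z^{O(1)}e^{-\kappa L}).\]
This is $O(1)$ for small $\theta$. By Markov's inequality, $\mathcal E(a)\gg_\varepsilon1$ outside a set of $\varepsilon e^{\rho L}$ points. Lemmas \ref{region} and \ref{mass} complete the proof.
\end{proof}

\section{Noncongruence lattices}

We need the following theorem of Prasad and Rapinchuk \cite[Theorem B]{PR}; see \cite{Ra} for a more general form.

\smallskip
\noindent(CSP) \emph{Assume the Margulis--Platonov conjecture for $G$. Let $S$ consist of all but finitely many of the primes that split completely in a finite Galois extension of $k$ splitting $G$. Then every subgroup of finite index in $G(\oo_k[S^{-1}])$ is a congruence subgroup.}
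\smallskip

The Margulis--Platonov conjecture says that every noncentral normal subgroup of $G(k)$ is the preimage of an open normal subgroup of the product of the anisotropic nonarchimedean groups $G(k_v)$. For type $A_1$, for spin groups of quadratic forms, and for type $D_m$ with $m\ge4$ and no triality, see \cite[Chapter 9]{PlR}. The general case is in \cite{OAI}.

Fix a subgroup $\Gamma_0\subseteq\Gamma\cap P_0$ that is normal and of finite index in $\Lambda$. Every subgroup of finite index in $\Lambda$ contains a subgroup $N\subseteq\Gamma_0$ that is normal and of finite index in $\Lambda$, and is dense in a level $P\subseteq P_0$ for the congruence topology. To see this, first make it normal, and then intersect it with a level contained in its closure.

For such $N$ and $P$, put $\Gamma_1=\Gamma_0\cap P$. The group $P/\Gamma_1$ embeds in $P_0/\Gamma_0$. So it has at most $r$ maximal normal subgroups, where \emph{$r$ does not depend on $N$}.

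Let $S$ be the set of primes outside $V_P$ that split completely in $k_{U_P}$ and are unramified over a rational prime greater than $3$. For a finite set $S'\subseteq S$, Lemma \ref{class}(1) provides an element
\begin{equation}\label{nb}
g\in H(k)\cap\Big(\prod_{\pp\in S'}\mu(\varpi_\pp)\Big)U_P .
\end{equation}

\begin{lemma}\label{indep}
One can choose $S'$, with at most $r$ elements, so that $\Gamma_1(P\cap gNg^{-1})=P$.
\end{lemma}

\begin{proof}
Let $\widehat G$ be the completion of $G(k)$ with respect to its arithmetic subgroups, and let $C$ be the kernel of $\widehat G\to G(\A_f)$. Let $\varphi:P\to\Sigma$ be a map onto a finite simple group that is trivial on $\Gamma_1$. It extends to the closure $\widehat P$ of $P$ in $\widehat G$. Since $\Gamma_1$ is dense in $\bar P$, we have $\varphi(C)=\Sigma$.

Put $C_\varphi=C\cap\ker\varphi$, and identify $C/C_\varphi$ with $\Sigma$. The kernel of $\varphi$ defines a continuous homomorphic section $s:\bar P\to\widehat P/C_\varphi$ whose image centralizes $\Sigma$. Say that $\varphi$ \emph{extends at} $\pp\in S$ if the preimage of $G(k_\pp)$ in $\widehat G$ normalizes $C_\varphi$, and $s|_{\bar P_\pp}$ extends to a continuous homomorphic section over $G(k_\pp)$ whose image centralizes $\Sigma$.

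We claim that $\varphi$ fails to extend at some $\pp\in S$. Suppose otherwise. Let $\bar\Delta\subseteq G(\A_f)$ be the group generated by $\bar P$ and the $G(k_\pp)$ for $\pp\in S$. Let $E$ be its preimage in $\widehat G$, modulo $C_\varphi$. The centralizer of $\Sigma$ in $E$ is a central extension of $\bar\Delta$. In this extension, lifts of $G(k_\pp)$ commute with lifts of elements that are trivial at $\pp$, because $G(k_\pp)$ is perfect. So $s$ and the local sections combine to a section over $\bar\Delta$, and $E\cong\Sigma\times\bar\Delta$.

Projection to $\Sigma$ now extends $\varphi$ to the $S$-arithmetic group $G(k)\cap\bar\Delta$. By (CSP), $\varphi$ is trivial on a congruence subgroup of $P$. This contradicts the density of $\Gamma_1$, and proves the claim.

Choose one such prime for each maximal normal subgroup of $P/\Gamma_1$, and let $S'$ be the set of chosen primes. Put $P_1=P\cap gPg^{-1}$. By density,
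\[\Gamma_1P_1=P,\qquad P_1\cdot gNg^{-1}=gPg^{-1}.\]
The first equality shows that $\Gamma_1(P\cap gNg^{-1})$ is normal in $P$. Suppose it is a proper subgroup. Then one of the maps $\varphi$ is trivial on it. By the second equality, $\varphi|_{P_1}$ extends to a homomorphism $\varphi'$ on $gPg^{-1}$.

The maps $\varphi$ and $\varphi'$ agree on the closure of $P_1$ in $\widehat G$, which contains $C$. So the closure of $gPg^{-1}$ also normalizes $C_\varphi$. Moreover $\varphi'$ defines a section over $g\bar Pg^{-1}$ that centralizes $\Sigma$ and agrees with $s$ where both are defined.

Let $\pp\in S'$. The $\pp$-components of $\bar P$ and $g\bar Pg^{-1}$ are the groups $K_0$ and $K_1$ of Lemma \ref{central}, and they generate $G(k_\pp)$. Apply that lemma to the centralizer of $\Sigma$ over $G(k_\pp)$. It shows that $\varphi$ extends at $\pp$. This holds for every $\pp\in S'$, contrary to the choice of $S'$.
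\end{proof}

A subset of $\Lambda$ that is a union of cosets of a subgroup of finite index has a well defined \emph{density}.

\begin{theorem}\label{cover}
For each $\varepsilon>0$ there are finitely many $g_j\in H(k)$ such that $\Lambda\setminus\bigcup_jg_j^{-1}\Gamma g_j$ has density less than $\varepsilon$.
\end{theorem}

\begin{proof}
Put $b=[\Lambda:\Gamma]$. Let $N$ be as above and let $x\in\Lambda$. We show that finitely many $H(k)$-conjugates of $\Gamma$ cover a proportion at least $b^{-2}|W|^{-r}$ of the coset $xN$. This bound is independent of $N$. The theorem follows by applying it repeatedly to the cosets that remain uncovered, with smaller and smaller $N$.

Take $g$ from Lemma \ref{indep}. Let $l_0$ be the class of $g^{-1}$ in $\prod_{\pp\in S'}H(k_\pp)/H(\oo_\pp)$, and let $\mathcal F$ be its orbit under $\mathcal K$. Since $\mu$ is minuscule, $\mathcal F$ is a product of flag varieties over the residue fields. As $N$ is dense in $\bar P$, it is transitive on $\mathcal F$. By the Bruhat decomposition it has at most $|W|^r$ orbits on $\mathcal F\times\mathcal F$.

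Suppose that $y\in\Lambda$ fixes $l_0$. The commutator $gyg^{-1}y^{-1}$ has a canonical lift to $G(k)$. This lift is integral outside $V_P$. For $v\in V_P$ it lies in $\bar P_v$, by \eqref{nb} and because $y$ normalizes $\bar P_v$. Hence
\begin{equation}\label{conj}
gyg^{-1}\in Py\subseteq\Lambda .
\end{equation}

By transitivity, some $y\in xN$ fixes $l_0$. Lemma \ref{indep} gives $\Lambda=\Gamma P=\Gamma(P\cap gNg^{-1})$. So there is $u\in N$ with $gyug^{-1}\in\Gamma$. Thus $xN\cap g^{-1}\Gamma g$ is nonempty, and it is a coset of $N\cap g^{-1}\Gamma g$. By \eqref{conj}, applied to the stabilizer of $l_0$ in $N$, this subgroup has index at most $b|\mathcal F|$ in $N$. The elements of the coset fix $l_0$.

Conjugating by $N$, we get for each $l\in\mathcal F$ a set $B_l\subseteq xN$ of relative density at least $1/(b|\mathcal F|)$. It lies in a conjugate of $\Gamma$, and its elements fix $l$. The relative density of $B_l\cap B_{l'}$ is at most the reciprocal of the size of the $N$-orbit of $(l,l')$. So the sum of these densities over all pairs is at most $|W|^r$. By the Cauchy--Schwarz inequality, $\bigcup_lB_l$ has relative density at least $b^{-2}|W|^{-r}$.
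\end{proof}

\section{Admissible vectors and translation lengths}

For a set $\Omega\subseteq\Lambda$ that is stable under conjugation, put
\[I(\Omega,L)=\int_{\Lambda\backslash\Hy^n}\#\{\gamma\in\Omega\text{ hyperbolic}:\ell(\gamma)\le L,\ d(z,A_\gamma)\le1\}\,dz .\]

\begin{lemma}\label{cheb}
Suppose that $\Omega$ is stable under conjugation, has density $\nu$, and is the complement of a finite union of subgroups of finite index. Then $I(\Omega,L)=(c_n\nu+o(1))e^{2\rho L}$, where $c_n$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $\Lambda'$ have finite index in $\Lambda$. Weight each $\gamma\in\Lambda$ by the permutation character of $\Lambda/\Lambda'$. The weighted integral is the corresponding integral for $\Lambda'$ itself. Grouping elements by their oriented axes shows that it equals a constant depending on $n$ times $\sum\ell\lfloor L/\ell\rfloor$. The sum runs over the lengths $\ell$ of the oriented primitive closed geodesics of $\Hy^n/\Lambda'$.

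By the prime geodesic theorem \cite{GW,Ro}, the number of these geodesics of length at most $L$ is asymptotic to $e^{2\rho L}/(2\rho L)$. So the weighted integral is asymptotic to $c_ne^{2\rho L}$. Note that the permutation character has mean $1$.

The indicator of $\Omega$ is a class function on a finite quotient of $\Lambda$, and its value at an element depends only on the cyclic group that the element generates. By Artin's induction theorem it is a rational linear combination of permutation characters. The lemma follows by linearity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Hyperbolic elements of $\widetilde\Gamma$ are admissible by \S2.3. Part (2) is the first claim of Theorem \ref{many}, since then $\Gamma=\Lambda$.

We next bound the exceptions in (1). Given $\varepsilon>0$, take $\delta$ from Theorem \ref{many}, valid for all $i$. By Theorem \ref{cover} there is a finite family of $H(k)$-conjugates of $\Gamma$ whose complement $\Omega$ in $\Lambda$ has density less than $\varepsilon\delta$. We may enlarge the family so that it is stable under conjugation by $\Lambda$.

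Conjugation by $H(k)$ preserves trace vectors. So if $a\in\cR_i(L)$ is not in $\chi(\widetilde\Gamma)$, every element of $\Lambda_i$ with trace vector $a$ maps into $\Omega$. By Lemma \ref{cheb}, the sum of $M(a)$ over all such $a$ is at most
\[2I(\Omega,L)\le(2c_n\varepsilon\delta+o(1))e^{2\rho L}.\]
By Theorem \ref{many}, the number of such $a$ is at most $(1+2c_n+o(1))\varepsilon e^{\rho L}$. As $\varepsilon$ is arbitrary, it is $o(e^{\rho L})$.

It remains to prove the asymptotic formulas. Consider any union of sets $\sigma\cR_i(L)$ with $\sigma\in\mathfrak S$. These sets lie in the $\Q$-subspaces $\sigma\fA_i(k)$ of $\fB$, which all have the same dimension. Two distinct subspaces meet in a proper subspace, which contributes $o(e^{\rho L})$ points by Lemma \ref{lattice}.

If two of the subspaces coincide, the resulting identification is $k$-linear, or, for $n=3$, possibly semilinear for an automorphism of $k$ fixing $v_0$. In both cases it commutes with $d_L$ on adelic points. So Lemmas \ref{lattice} and \ref{region} apply to the union of the corresponding Jordan sets. The size of our union is therefore asymptotic to a positive multiple of $e^{\rho L}$. Taking only $\sigma=1$ completes (1).

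For (3), by (1) and Lemma \ref{region} it suffices to count the lengths of generic admissible vectors. If $a$ is generic of length $\ell$, then $p_a$ is the minimal polynomial of $e^\ell$ over $k'$. So two generic vectors have the same length exactly when they lie in one orbit of $\mathfrak S$. These orbits are free, since $p_a(\pm1)\ne0$. Hence the number of lengths is
\[|\mathfrak S|^{-1}\,\Big|\bigcup_{i,\sigma}\sigma\cR_i(L)\Big|+o(e^{\rho L}).\]
The sets $\cR_i(L)$ depend only on $\Lambda$, and (3) follows.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{salem} and \ref{mult}]
Let $\Gamma$ be classical over $K$. By \cite[Theorem 5.2]{ERT}, each $\lambda=e^{\ell(\gamma)}$ is a Salem number with $K\subseteq\Q(\lambda+\lambda^{-1})$. When the trace vector is generic, $p$ is the minimal polynomial of $\lambda$ over $K$, so $\deg_K\lambda=2m$.

Conversely, let $\lambda$ satisfy the conditions of Corollary \ref{salem}, with minimal polynomial $p$ over $K$. The other conjugates of $p$ have all their roots on the unit circle, so (A2) holds. Now apply Theorem \ref{main} with $L=\log Q$.

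The imprimitive closed geodesics account for $O(Le^{\rho L/2})$ lengths. So Corollary \ref{mult} follows from Theorem \ref{main}(3) and the prime geodesic theorem.
\end{proof}

\section{The lattices $\mathrm{SO}^+(n,1;\Z)$}

In this section an \emph{integral lattice} is a free $\Z$-module $M$ of finite rank with a nondegenerate symmetric bilinear form. Its discriminant group $M^\#/M$ carries a form with values in $\Q/\Z$.

\begin{lemma}\label{glue}
Let $M$ have signature $(j,1)$ and an isometry $g$ with an eigenvalue $\lambda>1$. Suppose that $M^\#/M$ is an orthogonal sum $A_+\perp A_-$, where $g$ acts on $A_\pm$ by $\pm1$. Then $\log\lambda$ is a translation length of $\Gamma_n$ for all $n\ge j+7$.
\end{lemma}

\begin{proof}
Taking discriminant forms maps the Witt group of $\Q$ onto the Witt group of finite symmetric forms, and kills $\langle1\rangle$ \cite[Chapter IV]{MH}. Take a preimage of $-A_\pm$. After adding enough copies of $\langle1\rangle$, it is represented by a positive definite form of dimension at least $5$, by Meyer's theorem. A positive definite rational form of dimension at least $4$ represents $1$, so we can split off copies of $\langle1\rangle$ until the dimension is $3$. Let $N_\pm$ be an integral lattice in the resulting space.

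The form $A_\pm\perp N_\pm^\#/N_\pm$ is trivial in the Witt group, so it has a subgroup equal to its own orthogonal complement. Let $g$ act on $N_\pm$ by $\pm1$. The two subgroups are then invariant, and they define an invariant unimodular overlattice of $M\perp N_+\perp N_-$.

Add $n-j-6\ge1$ copies of $\langle1\rangle$, acting on them by signs so that the determinant is $1$. The result is odd and unimodular of signature $(n,1)$, and hence is the standard lattice. The isometry preserves $\Hy^n$, since it has the positive eigenvalue $\lambda$, and its translation length is $\log\lambda$.
\end{proof}

Let $E$ be a quadratic extension of a totally real field $F$, with conjugation $x\mapsto\bar x$. Write the absolute different of $E$ as $\mathfrak{cr}$, where $\mathfrak c$ is an ideal of $F$ and $\mathfrak r$ is a product of distinct primes ramified over $F$. For $\alpha\in F^\times$ and a fractional ideal $\mathfrak a$ of $E$, give $\mathfrak a$ the form $\mathrm{Tr}_{E/\Q}(\alpha x\bar y)$. If $\mathfrak b=\alpha\mathfrak a\bar{\mathfrak a}\mathfrak{cr}$ is integral, this is an integral lattice with discriminant group $\oo_E/\mathfrak b$. Units of relative norm $1$ act on it as isometries.

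\begin{lemma}\label{twist}
Let $\mathfrak n$ be an integral ideal of $F$. If $E/F$ is ramified at a finite prime, then $\mathfrak b=\mathfrak{nr}$ for some $\mathfrak a$ and some totally positive $\alpha$. If it is not, the same holds exactly when $\mathfrak{nc}^{-1}$ has trivial Artin symbol in $\Gal(E/F)$.
\end{lemma}

\begin{proof}
We need $\mathfrak{nc}^{-1}$ to be a norm from $E$ in the narrow class group of $F$. By class field theory, the quotient of this group by the norms is the Galois group of the largest subextension of $E/F$ unramified at all finite primes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
Take $E=\Q(\lambda)$ and $F=\Q(\lambda+\lambda^{-1})$. A totally positive $\alpha$ gives signature $(d-1,1)$. Suppose first that Lemma \ref{twist} applies with $\mathfrak n=1$. Modulo a ramified prime we have $\lambda\equiv\bar\lambda=\lambda^{-1}$, so $\lambda\equiv\pm1$. Thus Lemma \ref{glue} applies to multiplication by $\lambda$, and any $n\ge d+6$ will do.

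In the remaining case $E/F$ is unramified at all finite primes and $\mathfrak c$ has Artin symbol $-1$. Then $F\ne\Q$, so $d\ge4$. The symbol of a principal ideal $(\alpha)$ is the product of the signs of $\alpha$ at the nonidentity places of $F$. By allowing $\alpha$ to be negative at just one of these places, we get a unimodular lattice of signature $(d-3,3)$. It is even, because $1=\vartheta+\bar\vartheta$ for some $\vartheta\in\oo_E$. Hence $d\equiv6\bmod8$. This proves the second claim.

Continue with this case. Let $e^{\pm i\theta_j}$, with $0<\theta_j<\pi$, be the nonreal conjugates of $\lambda$. The numbers $\theta_j$ and $\pi$ are linearly independent over $\Q$ \cite{Sa}. For an odd prime $q$, the element
\[\beta_q=\lambda^{-(q-1)/2}(\lambda^q-1)/(\lambda-1)\in\oo_F\]
has the conjugates $\sin(q\theta_j/2)/\sin(\theta_j/2)$ at the nonidentity places. By Vinogradov's theorem and Weyl's criterion, the vectors $(q\theta_j/4\pi)_j$ are equidistributed modulo $1$ as $q$ runs over the primes. So we can choose $q$ for which exactly one of these conjugates is negative. Then $(\beta_q)$ has symbol $-1$, and some prime $\pp$ dividing $\beta_q$ is inert in $E$.

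Lemma \ref{twist}, with $\mathfrak n=\pp$, gives a lattice $M$ of signature $(d-1,1)$ with discriminant group $\oo_E/\pp$. On this group $\lambda^q=1$. If $\lambda\equiv1\bmod\pp$, Lemma \ref{glue} finishes the proof.

Otherwise, let $\zeta$ be a primitive $q$th root of unity, and let $\mathfrak q$ be the kernel of the map $\Z[\zeta]\to\oo_E/\pp$ sending $\zeta$ to $\lambda$. This prime does not divide $q$. Conjugation preserves it and acts nontrivially on $\Z[\zeta]/\mathfrak q$, so it is inert over $\Q(\zeta+\zeta^{-1})$. The extension $\Q(\zeta)/\Q(\zeta+\zeta^{-1})$ is ramified at $1-\zeta$. So Lemma \ref{twist} gives a positive definite lattice $N$, with the isometry $\zeta$, whose discriminant group is the sum of $\Z[\zeta]/\mathfrak q$ and a $q$-group on which $\zeta$ acts trivially.

Let $e$ be the dimension of $\oo_E/\pp$ over $\Z[\zeta]/\mathfrak q$. The discriminant form of $M$ and the $\mathfrak q$-part of that of $N^e$ are traces of hermitian forms over this finite field. Such hermitian forms are classified by their dimension, so there is an equivariant anti-isometry between the two. Gluing along its graph gives an overlattice of $M\perp N^e$ that is stable under $\lambda\oplus\zeta$, with trivial action on its discriminant group. Lemma \ref{glue} now applies.
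\end{proof}

We do not know whether, in the exceptional case, the least such $n$ is bounded in terms of $d$.

\end{document}
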